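\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{pro-def}[thm]{Proposition-Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\roman*)}

\newcommand{\bC}{\mathbf{C}}\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\mathbf{P}}\newcommand{\bD}{\mathbf{D}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
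\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Alb}{\mathrm{Alb}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\gr}{\mathrm{gr}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\dto}{\dashrightarrow}\newcommand{\st}{\star}

\title{Algebraic approximations of compound Moishezon varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold has an algebraic approximation whenever it is bimeromorphic to the top of a tower, of any length, of fibrations with Moishezon general fibers. Consequently, a compact K\"ahler manifold without algebraic approximation has a meromorphic fibration whose very general fiber has positive dimension and algebraic dimension zero.
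\end{abstract}

\maketitle

\section{Introduction}

An \emph{algebraic approximation} of a compact K\"ahler manifold $X$ is a deformation $\cX\to\Delta$ of $X$ whose projective members are dense near the central fiber. The Kodaira problem asks when such a deformation exists. It always does for surfaces~\cite{Kod} and for threefolds~\cite{Lin3}, while Voisin~\cite{Voi} found counterexamples in each dimension $\ge 4$.

In higher dimension, there are several positive results for fibrations $f:X\to B$ with $B$ projective. Claudon~\cite{Cla} treated smooth fibrations in abelian varieties. Lin allowed singular fibers when $B$ is a curve~\cite{Lin1} and when the fibers are elliptic curves~\cite{Lin2} (see also~\cite{CHL}), and he asked in~\cite[Question 1.1]{Lin1} whether these restrictions on the dimensions can be removed. Recently, Hacon and Wang~\cite[Theorem 1.4]{HW} settled the case where $X$ has canonical singularities and a multiple of $K_X$ comes from $B$.

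These statements cannot be iterated, because the total space is not projective. Iteration leads to a class of varieties studied by Fujiki~\cite{FujS}. A compact variety $X$ in the class $\cC$ is \emph{compound Moishezon} if there are dominant meromorphic maps
\begin{equation}\label{eq-tower}
X=X_n\dto X_{n-1}\dto\cdots\dto X_0=\{\text{point}\}
\end{equation}
whose very general fibers have Moishezon irreducible components.

\begin{que}\label{que}
Does every compound Moishezon K\"ahler manifold have an algebraic approximation?
\end{que}

Lin's question is part of the case $n=2$. The approximations of~\cite{Cla,Lin1} are \emph{tautological families}: one covers $B$ by open subsets and reglues their preimages by translations. This leaves the fibers unchanged, so it cannot work for $n\ge3$. For instance, a very general $3$-dimensional torus with a full flag of subtori is compound Moishezon, but the fibers of its algebraic reduction are not algebraic. Moreover, a deformation of one floor of~\eqref{eq-tower} need not lift to the next one. We will construct a tautological family which deforms all the floors at once, and obtain the following result.

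\begin{thm}\label{thm-main}
Let $G$ be a finite group and $f:X\to Y$ a $G$-equivariant fibration between normal compact varieties in the class $\cC$. Assume that $Y$ is compound Moishezon and that a general fiber of $f$ is Moishezon. Then $f$ has a deformation
$$\cX\to\cY\to\Delta$$
over a ball, $G$-equivariantly locally trivial over $Y$ (see Definition~\ref{def-lt}), such that $\cX_t$ is Moishezon for a dense set of $t\in\Delta$. If $Y$ is Moishezon, then $\cY=Y\times\Delta$.
\end{thm}

When $Y$ is a curve and the fibers are abelian varieties, this recovers the existence statement of~\cite[Theorem 1.2]{Lin1}. When $f$ is the identity, it answers Question~\ref{que}, and shows that every counterexample to the Kodaira problem involves varieties without meromorphic functions.

\begin{cor}\label{cor-main}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item If $X$ is compound Moishezon, then $X$ has an algebraic approximation.
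\item If $X$ has no algebraic approximation, then there is a meromorphic fibration $X\dto Y$ whose very general fiber $F$ satisfies $\dim F>0$ and $a(F)=0$.
\end{enumerate}
\end{cor}

Statement i) holds for every K\"ahler model in the bimeromorphic class, with no condition on the canonical bundle. It becomes false if a single floor of the tower is allowed to have fibers bimeromorphic to arbitrary tori, since the first examples in~\cite{Voi} are blow-ups of tori.

The guiding idea is the following. Let $H$ be an iterated extension of polarizable Hodge structures, and let $\bU$ be the unipotent radical of its Mumford--Tate group. Then a dense set of $\bU(\bR)$-conjugates of $H$ is polarizable. As $\bU$ commutes with all morphisms of Hodge structures, a deformation of $X$ in the direction of $\bU$ should preserve all subvarieties and all blow-ups. This is analogous to Verbitsky's theorem on twistor deformations~\cite{Ver}.

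To realize such a deformation, we dominate $X$ by a fibration in quotients of complex Heisenberg groups, and we reglue along the flows of right-invariant vector fields. These fields have poles on a given compact model, and the main point is to show that the ones we need do not. For this we use that meromorphic invariants of jets are constant along the fibers of an algebraic reduction, a principle we borrow from Dumitrescu~\cite{Dum}. The idea of selecting by Hodge theory the deformations which survive a modification appears, for elliptic fibrations, in~\cite{Lin2}.

Section~\ref{sec-prelim} collects general results. Section~\ref{sec-str} gives the structure theorem that we need, which is close to Fujiki's description of the fibers of the algebraic reduction in~\cite[Theorem 1]{FujS}. We construct the tautological family in Section~\ref{sec-taut}, and prove Theorem~\ref{thm-main} and Corollary~\ref{cor-main} in Section~\ref{sec-dense}.

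\section{Preliminaries and general results}\label{sec-prelim}

\subsection{Basic notions and conventions}

Varieties are reduced and irreducible. Compact varieties are always in the class $\cC$, that is, bimeromorphic to compact K\"ahler manifolds. A \emph{fibration} is a surjective morphism with irreducible general fiber, and meromorphic fibrations are defined likewise. A \emph{cover} is a dominant generically finite meromorphic map. We write $\cM(X)$ for the field of meromorphic functions on $X$ and $a(X)$ for its transcendence degree. Every meromorphic map from $X$ to a projective variety factors through the algebraic reduction of $X$.

A meromorphic map $X\dto Y$ is \emph{Moishezon} if $X$ is bimeromorphic over $Y$ to a subvariety of $\bP(E)$ for some coherent sheaf $E$ on $Y$. Covers are Moishezon, and Moishezon maps are stable under composition and dominant base change. If $g\circ f$ is Moishezon, then so is $f$. The preimage of a Moishezon subvariety under a Moishezon morphism has Moishezon components.

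\begin{Def}\label{def-lt}
A deformation $\cX\to\cY\to\Delta$ of $f:X\to Y$ is \emph{locally trivial over $Y$} if $\cY$ is covered by open subsets of the form $U_i\times\Delta$, with $U_i\subset Y$ open, over which $\cX\to\cY$ is isomorphic to $f^{-1}(U_i)\times\Delta\to U_i\times\Delta$. It is \emph{$G$-equivariantly} so if the action of $G$ on $f$ extends to an action over $\Delta$ which permutes these charts and is given in them by the original action.
\end{Def}

\subsection{Results of Campana and Fujiki}\label{ssec-CF}

\begin{thm}[\cite{Cam81,Cam85,FujA}]\label{thm-CF}
Let $f:X\to Y$ be a fibration of compact varieties, with $X$ smooth.
\begin{enumerate}
\item There is a factorization $X\dto Y'\to Y$ which induces the algebraic reduction on a very general fiber.
\item There is a factorization $X\dto\Alb(X/Y)\to Y$, functorial in $f$, which induces the Albanese map on a general fiber.
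\item If a very general fiber of $f$ is Moishezon, then all the fibers have Moishezon components, and the map $X\dto\Alb(X/Y)$ is Moishezon.
\end{enumerate}
\end{thm}

A \emph{torus fibration} is a fibration $p:T\to B$ of compact manifolds which restricts to a smooth family of complex tori $T^\st\to B^\st$ over a Zariski open subset. We shrink $B^\st$ and modify $T$ and $B$ over its complement freely. The groups $H_1(T_b,\bZ)$ form a variation of Hodge structures $\bH$ of weight $-1$, and a K\"ahler class on a modification of $T$ polarizes $\bH_\bR$. We set
$$\cH=\bH\otimes\cO,\qquad \cF=F^0\cH,\qquad\cE=\cH/\cF,$$
and we use the same symbols for their pullbacks. A flat section $\lambda$ of $\bH_\bC$ defines a translation vector field $v_\lambda$ on $T^\st$.

The largest abelian subvariety of a very general fiber defines a subvariation of $\bH$, which is polarizable. Indeed, the real polarization provides a monodromy invariant definite form on the N\'eron--Severi group of this abelian variety. So the monodromy acts on that group through a finite quotient, and we can average an ample class. If the general fiber is an iterated extension of abelian varieties, repeating this gives a canonical filtration of $\bH$ with polarizable quotients.

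Suppose that $B$ is projective. A polarizable subvariation of $\bH$ defines an algebraic abelian scheme $C\to B^\st$. It acts meromorphically on $T$, and the quotient $T/C$ is a torus fibration (see~\cite[II]{Cam85} and~\cite{FujS}).

\begin{lem}\label{lem-alb}
Let $F$ be a general fiber of a fibration from a compound Moishezon manifold $X$. Then $\Alb(F)$ is an iterated extension of abelian varieties.
\end{lem}

\begin{proof}
After modifications and Stein factorizations, \eqref{eq-tower} consists of fibrations of K\"ahler manifolds. By Theorem~\ref{thm-CF} iii), the images of $F$ in the $X_i$ show that $F$ is compound Moishezon. So we may assume that $F=X$. If $F_i$ is a general fiber of $X_i\to X_{i-1}$, the sequence $0\to H^1(X_{i-1},\bQ)\to H^1(X_i,\bQ)\to H^1(F_i,\bQ)$ is exact and its last term is polarizable. We conclude by induction on $i$.
\end{proof}

\subsection{The unipotent radical of the Mumford--Tate group}

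Let $H$ be a finite direct sum of pure rational Hodge structures, not necessarily polarizable. Let $\bU(H)$ be the unipotent radical of its Mumford--Tate group. Its Lie algebra $\fu$ is a rational Hodge structure of weight $0$. The map $\bU(H\oplus H')\to\bU(H)$ is surjective on rational, real and complex points. We will simply write $\bU$: each argument involves finitely many Hodge structures, and when a new one appears we lift the elements already chosen, keeping their Hodge types. The action of $\bU$ commutes with tensor products and with morphisms of rational Hodge structures. It is trivial on polarizable Hodge structures, because their Mumford--Tate groups are reductive. In particular, $\bU$ fixes rational Hodge classes.

Let $Y^\circ$ be a Zariski open subset of a compact K\"ahler manifold $Y$. Its cohomology has a mixed Hodge structure, functorial for holomorphic maps which extend meromorphically, and a logarithmic form is determined by its class~\cite{Del,FujD}. We call a class in $H^k(Y^\circ)$ \emph{pure} if it lies in $W_k$, which is the image of $H^k(Y)$. The group $\bU$ acts on pure classes. By strictness, a pure class which is a pullback is the pullback of a pure class. Therefore
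\begin{equation}\label{eq-fix}
\text{$\bU$ fixes every pure class pulled back from a smooth quasi-projective variety.}
\end{equation}

\section{Torus fibrations and their Heisenberg torsors}\label{sec-str}

\subsection{Primitive torus fibrations}

A torus fibration $p:T\to B$ is \emph{primitive} if $B$ is projective, $a(T)=\dim B$, and a general fiber is an iterated extension of abelian varieties. Let $\Xi(T)$ be the quotient of $\Pic(T)$ by the line bundles which have a nonzero meromorphic section.

\begin{lem}\label{lem-prim}
Let $p:T\to B$ be a primitive torus fibration.
\begin{enumerate}
\item No proper subvariety of $T$ dominates $B$.
\item If a line bundle $L$ is nonzero in $\Xi(T)$, then all the sheaves $R^ip_*L$ are torsion.
\item The pullback of any coherent sheaf $E$ to a suitable cover of $T$ has a filtration with quotients of rank at most one.
\end{enumerate}
\end{lem}

By i), every cover of $T$ is finite \'etale over a Zariski open subset of $B$, so it is a primitive torus fibration over a cover of $B$. For the same reason we may assume that $T$ is K\"ahler.

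\begin{proof}
We use induction on the relative dimension, the case $T=B$ being clear. Let $C\neq0$ be an abelian scheme as in \S\ref{ssec-CF} and let $\pi:T\to T_1=T/C$. Then $T_1\to B$ is primitive.

We claim that the restriction of any coherent sheaf $E$ to a general fiber of $\pi$ is translation invariant. For $x\in T_b$, let $E_x$ be the pullback of $E$ by the orbit map $C_b\to T_b$ of $x$. Fix a relatively ample $\cO(1)$ on $C$ and $n\gg0$. For general $x$, the spaces $H^0(E_x(n))$ are the fibers of a coherent sheaf on $T$, and a basis of this space defines a point of the relative Quot scheme of $C/B^\st$. This gives a $\mathrm{GL}$-equivariant meromorphic map from the frame bundle to the Quot scheme. By Rosenlicht's theorem~\cite{Ros}, invariant rational functions separate the general orbits in the closure of its image. These functions descend to $T$, so they are constant on $T_b$. Hence $E_x\simeq E_{x'}$ for general $x,x'\in T_b$, which proves the claim. By~\cite[Theorem 4.17]{Muk}, $E_x$ is then a direct sum of bundles $M\otimes U$, with $M\in\Pic^0(C_b)$ and $U$ unipotent.

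i) A subvariety $Z$ which dominates $B$ dominates $T_1$ by induction. The claim for $\cO_Z$ gives $Z=T$.

ii) The restriction of $L$ to a general fiber of $\pi$ lies in $\Pic^0$. If it is nontrivial, then the $R^j\pi_*L$ are torsion, so they vanish over a Zariski open subset of $B$ by i). Otherwise $L=\pi^*L_1$ and $R^j\pi_*L=L_1\otimes R^j\pi_*\cO$ over such a subset. There $R^j\pi_*\cO$ comes from $B$, and we apply the induction hypothesis to $L_1$.

iii) It suffices to show that a sheaf $E$ of rank $m\ge2$ acquires a subsheaf of rank strictly between $0$ and $m$ on some cover. For general $x$, the set of $M\in\Pic^0(C_b)$ with $\Hom(M,E_x)\ne0$ is finite, nonempty, and constant along the fibers of $\pi$. After passing to a cover we can choose such an $M$ meromorphically in $x$. The images of $\Hom(M,E_x)\otimes M\to E_x$ then define a subsheaf of $E$ of positive rank. So we may assume that $E_x\simeq M^{\oplus m}$.

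In this case the sheaf of trace-free endomorphisms of $E$ is generically a pullback from $T_1$. By induction, on some cover there is a nonzero trace-free meromorphic map $h:E\otimes L\to E$, with $L$ a line bundle. If $\det h=0$, we take its image. Otherwise $L^{m}$ has a nonzero meromorphic section, so on a cyclic cover $h$ becomes a non-scalar meromorphic endomorphism. On a further cover it has an eigenvalue, and we take the corresponding eigensheaf.
\end{proof}

\subsection{Heisenberg torsors}\label{ssec-heis}

Let $p:T\to B$ be a torus fibration with $T$ K\"ahler, $B$ projective, and $B^\st$ the complement of an ample divisor $\Sigma$. Let $\Omega^\bullet$ be the complex of relative forms with arbitrary poles over $\Sigma$. Its hypercohomology groups and the groups $H^j(T,\Omega^i)$ are projective $\bC[B^\st]$-modules. In this way $\cE^\vee=p_*\Omega^1$, $\cH^\vee=R^1p_*\Omega^\bullet$ and $\cF^\vee=R^1p_*\Omega^0$ become algebraic bundles on $B^\st$.

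The identity of $\cH$ is a class in $\mathbf{H}^1(T,\Omega^\bullet\otimes\cH)$. It is represented by a \v Cech cocycle $(y_{ij},\theta_i)$, where the functions $y_{ij}$ take values in $\cF$ and the $\theta_i$ are closed $\cH$-valued $1$-forms. The $y_{ij}$ define an $\cF$-torsor $T^\natural\to T^\st$ with fiber coordinates $y_i$, on which the forms $dy_i+\theta_i$ glue to a closed relative form $\theta$. Integrating $\theta$ identifies $T^\natural_b$ with the universal vector extension $\cH_b/\bH_b$. The form $\alpha=\theta\bmod\cF$ descends to $T$.

Let $L$ be a line bundle on $T$. Its Chern class on the fibers is an alternating form $q$ on $\bH$, with $q(\cF,\cF)=0$. On each smooth fiber, the Atiyah class of $L$ is represented up to sign by $q(y_{ij},\alpha)$. As $R^1p_*\Omega^1$ is torsion-free, the same is true in $H^1(T,\Omega^1)$. Hence the pullback of $L$ to $T^\natural$ has a relative connection, whose connection form on the $\bC^*$-bundle $L^\times$ reads
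$$\kappa=\frac1{2\pi\sqrt{-1}}\frac{d\zeta_i}{\zeta_i}+\kappa_i\pm q(y_i,\alpha).$$
Here $\zeta_i$ is a fiber coordinate on $L$ and $\kappa_i$ is a local section of $\Omega^1$. Note that $\kappa$ vanishes in the directions of $\cF$.

\begin{Def}
The \emph{Heisenberg torsor} attached to line bundles $L_1,\dots,L_r$ on $T$ is
$$P^\st=T^\natural\times_{T}L_1^\times\times_T\cdots\times_TL_r^\times\longrightarrow T^\st.$$
It is Zariski open in a fiber product of projective bundles over $T$, which fixes its meromorphic structure. We write $\Theta=(\theta,\kappa)$, where $\kappa$ and $q$ now have $r$ components.
\end{Def}

Let $\mathsf N_b$ be the simply connected complex group with Lie algebra $\cH_b\oplus\bC^r$, where $\bC^r$ is central and the bracket is $\pm q$. By the Appell--Humbert theorem, $P^\st_b\simeq\Gamma_b\backslash\mathsf N_b$ for a lattice $\Gamma_b\subset\mathsf N_b(\bR)$. The central part of the Maurer--Cartan form has the same shape as $\kappa$, so the two differ by a constant linear function of $\alpha$. Thus, up to an automorphism of the Lie algebra, $\Theta$ is the left-invariant Maurer--Cartan form on each fiber.

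A loop $c:[0,1]\to P^\st_b$ based at $x$ determines an element of $\Gamma_b$. Its logarithm is a right-invariant vector field $v_c$, defined near $x$. Solving the equation $g^{-1}dg=\Theta$ along $c$ gives
\begin{equation}\label{eq-hol}
\Theta(v_c(x))=\int_c\Theta+\frac12\iint_{\tau<\tau'}\bigl[\Theta(\dot c(\tau)),\Theta(\dot c(\tau'))\bigr]\,d\tau\,d\tau'.
\end{equation}
When $c$ moves to nearby fibers, this formula shows that $v_c$ is a germ of a vertical holomorphic vector field on $P^\st$. The real span of these germs is a local system of Lie algebras $\fn$, defined over $\bQ$, which is a central extension
$$0\to\bR^r\to\fn\to\bH_\bR\to0 .$$
The form $\Theta$ identifies the flat bundle $\cN=\fn\otimes\cO$ with $\cH\oplus\cO^r$. For $e\in\cF$, let $\tilde e\in\cN$ correspond to $(e,0)$. It is the unique lift of $e$ whose image in the tangent space of $\prod L_i^\times$ is zero. We have $[\tilde e,\tilde e']=0$.

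We need a second description of $\fn$. Choose Hermitian metrics on the $L_i$ over $T^\st$ whose Chern forms $\omega=(\omega_1,\dots,\omega_r)$ are translation invariant on each fiber. They are preserved by $\mathsf N_b(\bR)$, hence by the flows of $\fn$. So $\omega$ is invariant under the $v_\lambda$ for real $\lambda$. A section of $\fn$ acts on $\prod L_i^\times$ as the horizontal lift of $v_\lambda$ plus a rotation whose speed $h$ satisfies $dh=\pm\iota_\lambda\omega$. Therefore, as a smooth flat bundle, $\cN$ is $\cH\oplus\bC^r$ with
\begin{equation}\label{eq-conn}
\nabla(\lambda,h)=(\nabla\lambda,\ dh\mp\iota_\lambda\omega),\qquad \tilde e=(e,0).
\end{equation}
Here $\iota_\lambda$ is the contraction with the real translation field, extended $\bC$-linearly in $\lambda$. In particular, $\fn$ and the map $e\mapsto\tilde e$ are pulled back from $T^\st$. They are preserved by isomorphisms of torsors, because on a fiber such an isomorphism is affine on $T^\natural_b$ and respects the metrics up to constants.

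\begin{lem}\label{lem-triv}
Assume that $p$ is primitive and that $L_1,\dots,L_r$ form a basis of a free subgroup $\Xi\subset\Xi(T)$. Then $\cM(P^\st)=\cM(B)$. If a coherent sheaf $E$ on $T$ has a filtration whose quotients are torsion or have rank one with class in $\Xi$, then the pullback of $E$ to $P^\st$ has a meromorphic frame.
\end{lem}

\begin{proof}
Set $h^i(E)=R^ip_*E\otimes\cM(B)$, and extend this functor to direct limits. Let $\cS$ and $\cR=\cS\otimes\bigoplus_{n\in\bZ^r}L^n$ be the algebras of fiberwise regular functions on $T^\natural$ and on $P^\st$. Filter $\cS$ by the degree. The first page of the resulting spectral sequence is the Koszul complex $\Sym^\bullet\cF^\vee\otimes\bigwedge^\bullet\cF^\vee$. So $h^0(\cS)=\cM(B)$ and $h^1(\cS)=0$. Together with Lemma~\ref{lem-prim} ii), this gives for every line bundle $L$
$$h^1(L\otimes\cR)=0,\qquad \dim h^0(L\otimes\cR)\le1,$$
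with equality if $L\in\Xi$. A meromorphic function on $P^\st$ is a quotient of two elements of the same $h^0(L\otimes\cR)$, which proves the first statement. The second follows by induction on the length of the filtration.
\end{proof}

\subsection{The structure of compound Moishezon varieties}

\begin{pro}\label{pro-str}
Let $X$ be a normal compound Moishezon variety with a faithful action of a finite group $G$. There exist
\begin{enumerate}
\item a finite morphism $\tilde X\to X$ from a normal variety, Galois over $X/G$ with group $K$;
\item a $K$-equivariant primitive torus fibration $T\to B$ with unipotent local monodromies, and a Heisenberg torsor $P^\st$ over it;
\item a surjective morphism of projective manifolds $B'\to B$, and a Moishezon meromorphic fibration $P^\st\times_BB'\dto\tilde X$.
\end{enumerate}
Moreover, every $k\in K$ lifts to a bimeromorphic automorphism of $P^\st\times_BB'$. This lift is the product of an automorphism of the torsor covering $k:T\to T$ with a birational automorphism of $B'$.
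\end{pro}

\begin{proof}
\emph{Step 1.} Call a variety \emph{tame} if the relative Albanese map of its algebraic reduction is Moishezon. By functoriality, it is enough that this holds for some fibration over a projective base, and covers of tame varieties are tame. We show by induction on the dimension that $X$ has a tame cover.

We may assume that there is a fibration of K\"ahler manifolds $X\to Y$ with Moishezon fibers of positive dimension, where $Y$ is compound Moishezon. After a base change, $Y$ is tame and the family of abelian varieties $\Alb(X_y)$ has a polarization and a level $3$ structure. The classifying map to the fine moduli space is meromorphic~\cite{Bor}, so it factors through the algebraic reduction $Y\to B$. Thus the local system $H^1(X_y)$ is constant along a general fiber $Y_b$. By the invariant cycle theorem, $H^1(X_b)\to H^1(X_y)$ is surjective. So the map $\Alb(X/Y)\dto Y\times_B\Alb(X/B)$ is generically finite onto its image, and by Theorem~\ref{thm-CF} iii) the map
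$$X\dto Y\times_{\Alb(Y/B)}\Alb(X/B)$$
is Moishezon. As $Y$ is tame, $X\dto\Alb(X/B)$ is Moishezon.

\emph{Step 2.} Return to the original $X$. Let $X_1$ be a tame cover of $X$ which is Galois over $X/G$, with group $K_1$. Let $X_1\to B_1$ be its algebraic reduction and let $p:T_1=\Alb(X_1/B_1)\to B_1$. We claim that $p$ is primitive. By Lemma~\ref{lem-alb}, we only have to show that $a(T_1)=\dim B_1$.

Otherwise some prime divisor $Z\subset T_1$ dominates $B_1$. The map $T_1\dto\bP(p_*\cO(3Z))$ restricts on a general fiber to the quotient by a proper subtorus. Its target is projective, so it contracts the image of a general fiber of $X_1\to B_1$. This is absurd, because that image generates the torus. Hence $p$ is primitive, and $X_1\dto T_1$ is dominant by Lemma~\ref{lem-prim} i).

\emph{Step 3.} Embed $X_1$ bimeromorphically in $\bP(E)$, with $E$ coherent on $T_1$. By Lemma~\ref{lem-prim} iii), there is a cover $T\dto T_1$, Galois over $T_1/K_1$, on which $E$ has a filtration with quotients of rank at most one. The Galois conjugates of these quotients generate a finitely generated subgroup $\Xi\subset\Xi(T)$. Cyclic covers kill its torsion, and taking norms shows that a cover kills nothing else. So after enlarging the cover, $\Xi$ is free and still stable under the Galois group. By trivializing $\bH/3\bH$ we may also assume that the local monodromies are unipotent.

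Let $\tilde X$ be the normalization of $X$ in a dominant component of $X_1\times_{T_1}T$. It is Galois over $X/G$, and its group $K$ acts on a suitable model of $T\to B$. Let $P^\st$ be attached to a basis of $\Xi$. Since $T^\natural$ is defined by a canonical class and $\Xi$ is $K$-stable, each $k\in K$ lifts to $P^\st$ after shrinking $B^\st$, hence to $\tilde X\times_TP^\st$.

By Lemma~\ref{lem-triv}, $\tilde X\times_TP^\st$ is generically a family of subvarieties of a fixed projective space, parameterized by $P^\st$. As $\cM(P^\st)=\cM(B)$, its classifying map to the Hilbert scheme factors through $B$. So $\tilde X\times_TP^\st$ is bimeromorphic over $P^\st$ to $P^\st\times_BB'$ for some projective $B'$. The same argument, applied to the graphs of the maps induced by $k$ between the members of this family, gives the last statement.
\end{proof}

\section{The tautological family of a Heisenberg torsor}\label{sec-taut}

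In this section $p:T\to B$ is a torus fibration with $T$ K\"ahler and $B$ projective, whose general fiber is an iterated extension of abelian varieties. We assume that $\Sigma=B\setminus B^\st$ and $p^{-1}(\Sigma)$ are simple normal crossing divisors, and that the local monodromies are unipotent. We fix a finite group $K$ acting on $p$. The canonical extensions are denoted by $\bar\cH$, $\bar\cF$ and $\bar\cE$. They commute with pullbacks.

\subsection{The parameter space}\label{ssec-par}

Let $\bH^\gr$ be the graded variation of the canonical filtration of \S\ref{ssec-CF}. It is polarizable, so it is the first homology of an abelian scheme over $B^\st$. This scheme and its dual extend to quasi-projective semi-abelian schemes $A$ and $\hat A$ over $B$, whose Lie algebras are the canonical extensions~\cite[V.6.7 and Chapter VI]{FC}. Fix a compact K\"ahler manifold $W$ over $T$ which contains $T\times_B\hat A$ as a Zariski open subset.

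Up to a Tate twist, $H^i(T^\st,\bigwedge^j\bH^\gr_\bQ)$ is the eigenspace of $[2]^*$ in $H^{i+j}(T^\st\times_B\hat A,\bQ)$ for the eigenvalue $2^j$. So it carries a mixed Hodge structure, compatible with products, and the same holds over $B^\st$. Let
$$M\subset H^1(T^\st,\bH^\gr_\bQ)$$
be the subspace of pure classes. It has weight $0$ and types $(1,-1)$, $(0,0)$ and $(-1,1)$. By the invariant cycle theorem for $W\to B$, the restriction to the fibers $M\to\Hom(\bH_\bQ,\bH^\gr_\bQ)$ is surjective.

\begin{lem}\label{lem-phi}
There exist a $K$-invariant class $\phi_0\in M$ and $u\in\bU(\bR)$ such that $\phi=u\phi_0$ has type $(0,0)$ and restricts to an isomorphism $\bH_\bR\to\bH^\gr_\bR$.
\end{lem}

\begin{proof}
Let $M'\subset M$ consist of the classes whose restriction preserves the filtrations and induces a scalar multiple of the identity on $\bH^\gr$. This scalar is a $K$-invariant morphism of Hodge structures $M'\to\bQ$. It is surjective, since the real polarization splits the filtration of the local system $\bH_\bR$.

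Let $\mathbf L$ be a Levi subgroup, defined over $\bQ$, of the Mumford--Tate group of $M$. Then $1$ has a preimage $\phi_0\in M'$ fixed by $\mathbf L$, and by averaging we make it fixed by $K$. By Mostow's theorem~\cite{Mos}, the image of the Deligne torus lies in $u\mathbf Lu^{-1}$ for some $u\in\bU(\bR)$. So $u\phi_0$ has type $(0,0)$, and it still maps to $1$.
\end{proof}

From now on we identify the real variations $\bH_\bR$ and $\bH^\gr_\bR$ by means of $\phi$. Thus $\Lie A=\bar\cE$ and $(\Lie\hat A)^\vee=\bar\cF$. By the Leray--Hirsch theorem, the classes in $H^1(T^\st,\bH_\bC)$ and in $H^2(T^\st,\bC)$ can be written uniquely as
\begin{equation}\label{eq-LH}
\varepsilon\phi+\beta\qquad\text{and}\qquad\tfrac12q(\phi,\phi)+\langle\beta_1,\phi\rangle+\beta_2 .
\end{equation}
Here $\varepsilon$ is a flat endomorphism, $q$ is a flat alternating form, and $\beta,\beta_1,\beta_2$ are classes on $B^\st$ with values in $\bH^\gr_\bC$, in its dual, and in $\bC$. As $\phi$ is real of type $(0,0)$, these decompositions are isomorphisms of real mixed Hodge structures. So pure classes have pure coefficients, which are fixed by $\bU$ by~\eqref{eq-fix}. Therefore \emph{$\bU$ acts on a pure class by acting on $\phi$ in~\eqref{eq-LH} and keeping the coefficients.}

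Our parameter space is
$$V=\fu^{-1,1}\cdot\phi\subset M^{-1,1}.$$
Its elements are $K$-invariant. For $t\in V$, write $\bar t=\xi\phi$ with $\xi\in\fu^{1,-1}$. Lift $\phi_0$ to $H^2(W,\bQ)$ and keep the notation $\phi=u\phi_0$. The kernel of the restriction to $T^\st\times_B\hat A$ is spanned by divisor classes, so $\phi$ has type $(1,1)$ on $W$. Hence $\xi\phi$ is the class of a holomorphic $2$-form $\sigma_t$ on $W$. Along the zero section, $\sigma_t$ pairs the tangent vectors of $T$ with $\Lie\hat A$. This defines a form
$$\psi_t\in H^0(T,\Omega^1_T\otimes\bar\cF),$$
which depends linearly on $\bar t$.

\begin{lem}\label{lem-psi}
The $\cH$-valued form $\psi_t$ is closed on $T^\st$ and represents $\bar t$. Its pullback by any morphism $Q\to T$ from a projective manifold is zero.
\end{lem}

\begin{proof}
We have $[2]^*\sigma_t=2\sigma_t$, because this holds in cohomology. Expand $\sigma_t$ as a Fourier series in flat real coordinates $r^i$ on the fibers of $\hat A$. The relation forces $\sigma_t=\sum\psi_i\wedge dr^i$, where the $\psi_i$ are closed $1$-forms on $T^\st$. These are the components of $\psi_t$, which proves the first statement. The variety $Q\times_B\hat A$ is smooth and quasi-projective, so the pullback of $\sigma_t$ to it vanishes by~\eqref{eq-fix}.
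\end{proof}

All these objects can be pulled back by a dominant base change $B'\to B$ followed by modifications. They keep all their properties, except that $K$ need not act any more.

\subsection{Behavior along the boundary}

Let $P^\st$ be a Heisenberg torsor over $T$. Let $P$ be any compact K\"ahler manifold bimeromorphic to it and mapping holomorphically to $T$. We assume that a Zariski open subset of $P^\st$ is identified with the complement of a simple normal crossing divisor $\bigcup D_i\subset P$. The local monodromies of $\fn$ are unipotent. Let $\bar\cN$ be the canonical extension of $\cN$ to $P$.

Let $D_i^\circ$ be the complement in $D_i$ of the other components. The sections of $\fn$ which are invariant under the monodromy around $D_i$ form a local system on $D_i^\circ$, embedded in $\bar\cN_{|D^\circ_i}$. Let $\fn_i$ be the local subsystem of those which extend across $D_i^\circ$ as \emph{holomorphic} vector fields on $P$. It is closed under the bracket. The next statement is the heart of the proof.

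\begin{pro}\label{pro-key}
Let $t\in V$.
\begin{enumerate}
\item The map $e\mapsto\tilde e$ extends to a holomorphic map $\bar\cF\to\bar\cN$. So $\psi_t$ lifts to $\tilde\psi_t\in H^0(P,\Omega^1_P\otimes\bar\cN)$.
\item We have $\nabla\tilde\psi_t=0$ and $[\tilde\psi_t,\tilde\psi_t]=0$.
\item The pullback of $\tilde\psi_t$ to $D_i^\circ$ takes values in $\fn_i\otimes\cO$.
\end{enumerate}
\end{pro}

\begin{proof}
By Hartogs' theorem and continuity, it suffices to prove i) and iii) at a general point of one component $D=D_i$. They can be checked on any divisor which dominates $D$, in a model of any dominant base change. If $D$ dominates $B$, we replace it by the exceptional divisor of the blow-up of $D\times\{0\}\subset P\times\bP^1$. After flattening and taking a cover of $B$, we may then assume that $D$ dominates a component $\Sigma_0$ of $\Sigma$, and that $P\to B$ is smooth along a Zariski open subset $D^\circ\subset D$. We shrink $D^\circ$ freely.

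Choose rational functions $w,b_2,b_3,\dots$ on $B$ which are coordinates at a general point of $\Sigma_0=\{w=0\}$. Through a general $b\in\Sigma_0$ passes a small disc $\bD_b$ on which the $b_j$ are constant. An \emph{arc} is a section $\gamma$ of $P$ over such a disc with $\gamma(0)\in D^\circ$.

\medskip
\emph{Step 1: logarithmic forms, and proof of \textup{i)}.}
The family $p^{-1}(\bD_b)\to\bD_b$ is a K\"ahler degeneration with normal crossings and unipotent monodromy. Let $\Omega^\bullet$ now be its complex of relative logarithmic forms. By Steenbrink's theorem, the sheaves $R^jp_*\Omega^i$ are locally free, and $p_*\Omega^1$, $R^1p_*\Omega^\bullet$ and $R^1p_*\cO$ are the duals of $\bar\cE$, $\bar\cH$ and $\bar\cF$ (see~\cite{Ste}, \cite[Chapter 11]{PS}, and~\cite{Che} for non-reduced central fibers). So the construction of \S\ref{ssec-heis} applies to this complex. It gives an $\bar\cF$-torsor over the whole of $p^{-1}(\bD_b)$ and a relative \emph{logarithmic} form $\Theta'=(\theta',\kappa')$. Since $\fn$ and $e\mapsto\tilde e$ come from $T^\st$, we can compute them with $\Theta'$.

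Let $\gamma$ be an arc, and lift it holomorphically to this torsor. Along $D^\circ$, each coordinate $\zeta$ on the $L_i$ is a power of $w$ times a unit. We divide it by this power, which does not change the relative form $\Theta'$. We claim that $\Theta'$ extends to an isomorphism
\begin{equation}\label{eq-iso}
\gamma^*\bar\cN\simeq\bar\cH\oplus\cO^r .
\end{equation}

Let $w$ tend to $0$ in a sector, and consider a flat family of homotopy classes of loops $c_w$ based at $\gamma(w)$. By Clemens' retraction~\cite{Cle}, we can choose their images in $T$ to be continuous up to the boundary of the real oriented blow-up of the central fiber. Cut these images into a bounded number of pieces, each lying in a chart where $w=\prod w_j^{m_j}$, and straighten each piece in the coordinates $\log w_j$. We obtain loops of length $O(|\log w|)$ for a metric on the logarithmic tangent bundle. They lift with the same bound to a compact part of the torsor. By~\eqref{eq-hol}, $\Theta'(v_{c_w})$ grows at most like a power of $|\log w|$. So the matrix of $\Theta'$ in frames of the canonical extensions is single-valued with logarithmic growth, hence holomorphic. It is the identity on $\cO^r$ and on $\bar\cH$, which proves~\eqref{eq-iso}. As $\tilde e$ corresponds to $(e,0)$, the map $e\mapsto\tilde e$ is holomorphic along all general arcs. This proves i).

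\medskip
\emph{Step 2: proof of \textup{ii)}.}
The bracket vanishes because the $\tilde e$ commute. By i), $\nabla\tilde\psi_t$ is a logarithmic $2$-form on $P$. By~\eqref{eq-conn} it takes values in $\bC^r$ and equals $\pm\sum\psi_i\wedge\iota_{\lambda_i}\omega$, where $\psi_t=\sum\psi_i\lambda_i$ in a flat frame.

By averaging, represent $\phi$ by a closed form $\varphi$ invariant under the real $v_\lambda$. Then $\iota_\lambda\varphi=\lambda$. The invariant closed form $\omega$ can be written as $\frac12q(\varphi,\varphi)+\langle\beta_1,\varphi\rangle+\beta_2$, with $\beta_1$ and $\beta_2$ closed forms on $B^\st$. Hence
$$\pm\nabla\tilde\psi_t=q(\psi_t,\varphi)+\langle\beta_1,\psi_t\rangle .$$
By the discussion following~\eqref{eq-LH}, the components of the class of this form are the $\xi\cdot c_1(L_i)$. They vanish, since $c_1(L_i)$ is a rational Hodge class. A logarithmic form is determined by its class, so $\nabla\tilde\psi_t=0$.

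\medskip
\emph{Step 3: construction of holomorphic vector fields.}
We return to the global meromorphic form $\Theta$. Fix a rational frame of $\cH\oplus\cO^r$. Let $a$ bound the pole orders along $D$ of $\Theta$, of its inverse, and of the structure constants of the bracket. Set $k=4a$.

The $k$-jets of arcs form a bundle $Z^\circ\to D^\circ$, which is Zariski open in a compact K\"ahler manifold $Z$ projective over $D$. After a modification, the algebraic reduction $Z\to B_Z$ is holomorphic. Shrink $Z^\circ$ so that $Z^\circ\to B_Z^\circ$ is a topological fiber bundle. Let $S$ be a general fiber of $Z\to B_Z$. We may assume that $S^\circ=S\cap Z^\circ$ is the complement of a normal crossing divisor. The map $Z\to\Sigma_0$ factors through $B_Z$, so all the jets in $S^\circ$ lie over the same disc $\bD_b$.

Let $\gamma$ be an arc whose jet is a general point of $S^\circ$. A loop $c$ in $S^\circ$ based at this point lifts to a loop of arcs $\gamma_\tau$ based at $\gamma$. For small $w\ne0$, the loop $c_w:\tau\mapsto\gamma_\tau(w)$ lies in a fiber of $P^\st$. The fields $v_{c_w}$ form a monodromy invariant section $v_c$ of $\fn$ near $\gamma(0)$. Let $\fh$ be the real span of all the $v_c$. We claim that
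\begin{equation}\label{eq-h}
\fh\subset\fn_i .
\end{equation}

A tangent vector to $S^\circ$ is the $k$-jet of a vertical holomorphic vector field $\dot\gamma$ along an arc. It determines the Laurent series $\Theta(\dot\gamma)$ modulo $w^{k+1-a}$. This defines a $1$-form $\Theta_k$ on $S^\circ$ with values in a fixed finite-dimensional vector space. The image $\fs$ of the tangent space of the fiber of $Z\to B_Z$ under $\Theta_k$ defines a meromorphic map from $Z$ to a Grassmannian. So \emph{$\fs$ is constant along $S$}. Then $d\Theta_k$ takes values in $\fs$ too, and the Maurer--Cartan equation gives
$$[\fs,\fs]\subset\fs\pmod{w^{k+1-3a}}.$$
By~\eqref{eq-hol}, the series $\Theta(v_c(\gamma(w)))$ lies in $\fs$ modulo $w^{k+1-3a}$. It is therefore congruent to $\Theta(\dot\gamma)$ for some holomorphic field $\dot\gamma$ along $\gamma$, and
$$v_c(\gamma(w))-\dot\gamma(w)=O(w^{k+1-4a})=O(w).$$
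Thus $v_c$ is holomorphic along $\gamma$. When $\gamma$ moves in an open set of arcs, the loop $c$ moves with it and the flat section $v_c$ does not change. So $v_c$ is holomorphic near $\gamma(0)$, which proves~\eqref{eq-h}.

Let $\eta$ be any tangent vector to $Z$ at the jet of $\gamma$, and let $e=\psi_t(\eta)\in\bar\cF_b$. As $Z^\circ\to D^\circ$ is a submersion, iii) will follow once we show that $\tilde e\in\fh_\bC$.

\medskip
\emph{Step 4: the vector $e$ is a period of $S^\circ$.}
Arcs pass through smooth points of $p$. So $S$ maps to a reduced component of the central fiber of $p^{-1}(\bD_b)$, and $S^\circ$ avoids the other components. The torsor of Step 1 pulls back to an $\bar\cF_b$-torsor $S^\natural\to S$. The rescaled coordinates $\zeta$ give meromorphic sections of the $L_i$ over $S$, invertible on $S^\circ$. Hence $\theta'$ and $\kappa'$ restrict to forms on $S^\natural$ with logarithmic poles over $S\setminus S^\circ$. Letting $w\to0$, we see that the value of $v_c$ at $\gamma(0)$ under~\eqref{eq-iso} is given by~\eqref{eq-hol} for these forms.

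Let $F^0H_1(S^\circ,\bC)$ be the annihilator of the logarithmic $1$-forms. We claim that
\begin{equation}\label{eq-per}
e=\int_\delta\theta'\qquad\text{for some }\delta\in F^0H_1(S^\circ,\bC).
\end{equation}

A loop in $\hat A_b$ deforms to the nearby fibers, and defines an invariant flat section of $\bH_\bR^\vee$. This gives a map $\varpi:\bar\cH_b\to H^1(\hat A_b,\bC)$. On $\bar\cF_b=(\Lie\hat A_b)^\vee$ it sends an invariant form to its class, so it is injective there. Let
$$\rho:H_1(S^\circ,\bR)\to H^1(\hat A_b,\bR)$$
be the K\"unneth component of the pullback of $\phi\in H^2(W,\bR)$ to $S^\circ\times\hat A_b$. Pushing a product of two loops to a nearby fiber shows that $\rho(c)=\varpi(\int_c\theta')$.

Let $\hat A_b^{\mathrm{ab}}$ be the abelian quotient of $\hat A_b$. Since $\phi$ is a real $(1,1)$-class on $W$, the map $\rho$ comes from a morphism of real Hodge structures $H_1(S)\to H^1(\hat A_b^{\mathrm{ab}})(1)$. Its image is defined over $\bQ$. Indeed, $u$ acts trivially on the target, so $\rho=\rho_0\circ u^{-1}$, where $\rho_0$ is defined in the same way by the rational class $\phi_0$. Therefore the annihilator of the image of $\rho$ is the first homology of a semi-abelian subvariety $\hat A'_S\subset\hat A_b$. As $S$ varies, these subvarieties form an algebraic semi-abelian scheme $\hat A'\to B_Z^\circ$, after shrinking the base.

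Pull $\phi$ back to $Z^\circ\times_{B_Z}\hat A'$, and let $\phi'$ be its component for the eigenvalue $2$ of $[2]^*$. This is a pure class in $H^1(Z^\circ,\mathbf K)$, where $\mathbf K$ is the local system $H^1(\hat A'_S,\bR)$ pulled back from $B_Z^\circ$. It vanishes on $S^\circ$ by the definition of $\hat A'_S$. By the Leray spectral sequence it comes from $H^1(B_Z^\circ,\mathbf K)\subset H^2(\hat A',\bR)$. So $\xi\phi'=0$ by~\eqref{eq-fix}, which means that $\sigma_t$ pulls back to zero on $Z^\circ\times_{B_Z}\hat A'$.

It follows that the invariant form $e=\sigma_t(\eta,\cdot)$ vanishes on $\hat A'_S$. So $\varpi(e)$ lies in the image of $\rho_\bC$. By strictness, $\varpi(e)=\rho(\delta)$ for some $\delta\in F^0H_1(S^\circ,\bC)$. Now $\theta'\bmod\bar\cF_b$ is a logarithmic form on $S$, so $\int_\delta\theta'\in\bar\cF_b$. The injectivity of $\varpi$ on $\bar\cF_b$ gives~\eqref{eq-per}.

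\medskip
\emph{Step 5: the central component.}
We may check that $\tilde e\in\fh_\bC$ modulo the rational subspace $\fh\cap\bR^r$. Dividing by it amounts to replacing the $L_i$ by some of their tensor products. So assume that $\fh\cap\bR^r=0$. Let $\Lambda\subset\bar\cH_b$ be the complex span of the periods of $\theta'$ on $S^\circ$. The commutator of two loops gives an element of $\fh\cap\bR^r$, so $q$ vanishes on $\Lambda$.

The closed logarithmic form $\theta'\bmod\Lambda$ has no periods. It is therefore the differential of a holomorphic map $g:S^\natural\to\bar\cH_b/\Lambda$, which is $\bar\cF_b$-equivariant. Normalize $g$ to vanish at the base point. Modulo $\bar\cF_b$ it descends to the compact manifold $S$, where it is zero. Hence $S^\flat=g^{-1}(0)$ is a torsor over $S$ under $\bar\cF_b\cap\Lambda$, and we can lift our loops to it.

On $S^\flat$ the form $\theta'$ takes values in $\Lambda$, so all the brackets vanish. Thus $\kappa'$ is closed on $S^\flat$, and~\eqref{eq-hol} reads $v_c=(\int_c\theta',\int_c\kappa')$. As $\kappa'$ is closed and vanishes along the fibers of $S^\flat\to S$, it descends to a logarithmic form on $S$. Therefore $\int_\delta\kappa'=0$, and
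$$\tilde e=(e,0)=\Bigl(\int_\delta\theta',\int_\delta\kappa'\Bigr)\in\fh_\bC .$$
Together with~\eqref{eq-h}, this proves iii).
\end{proof}

\subsection{Construction of the family}

Let $\fn_\hol$ be the sheaf on $P$ of those sections of $\fn_\bC$, defined off the boundary, which lie in $\fn_i\otimes\bC$ along every $D_i^\circ$. It is stable under the complex conjugation of $\fn_\bC$. By Hartogs' theorem it consists of holomorphic vector fields on $P$. We regard $\bar\cN$ and $\fn_\hol$ as sheaves of groups for the law $s\cdot s'=s+s'+\frac12[s,s']$. We choose the sign of the bracket so that time-one flows define a local left action.

A \emph{primitive} is a local holomorphic section $s$ of $\bar\cN$ such that
$$s^{-1}\nabla s:=\nabla s-\tfrac12[s,\nabla s]=\tilde\psi_t .$$
It is \emph{admissible} if its restriction to each $D_i^\circ$ takes values in $\fn_i\otimes\cO$. If $s$ and $s'$ are primitives, then $s\cdot s'^{-1}$ is flat. If both are admissible, then $s\cdot s'^{-1}$ is a section of $\fn_\hol$, because a flat section of $\bar\cN$ is determined by its value at one point.

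\begin{lem}\label{lem-primitive}
Let $Q\subset P$ be a compact analytic subset with Moishezon components. There is a unique germ of a primitive $s_Q$ along $Q$ which vanishes on $Q$. It is admissible and depends polynomially on $\bar t$.
\end{lem}

\begin{proof}
Uniqueness follows from the remark above. Assume first that $Q=\{x\}$. Take coordinates $w_j$ centered at $x$ and adapted to the boundary. In a suitable frame of $\bar\cN$, the bracket is constant and $\nabla=d+\sum N_j\,dw_j/w_j$, with constant commuting nilpotent matrices $N_j$. Let $\partial=\sum w_j\,\partial/\partial w_j$ be the Euler field and $N=\sum N_j$. For a $\nabla$-closed holomorphic $1$-form $\chi$, set
$$I(\chi)(w)=\int_0^1\tau^{N}\,(\iota_\partial\chi)(\tau w)\,\frac{d\tau}\tau .$$
Then $I(\chi)(x)=0$ and $\nabla I(\chi)=\chi$. Indeed, the difference is closed and killed by $\iota_\partial$, and the Lie derivative along $\partial$ is invertible on terms of positive degree. By Proposition~\ref{pro-key} ii), we can define
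$$s_1=I(\tilde\psi_t),\qquad s_2=\tfrac12I\bigl([s_1,\tilde\psi_t]\bigr),$$
and $s_x=s_1+s_2$ is a primitive. In our frame, $\fn_i\otimes\cO$ is a constant subalgebra of $\ker N_i$, stable under all the $N_j$. As $\partial$ is tangent to $D_i$, Proposition~\ref{pro-key} iii) shows that $s_1$ and $s_2$ take values in this subalgebra along $D_i$. So $s_x$ is admissible.

For general $Q$, it suffices to show that $s_x$ vanishes on $Q$ near each $x\in Q$, since the $s_x$ then glue by uniqueness. Let $\nu:(\bC,0)\to(Q,x)$ be a holomorphic germ. Lemma~\ref{lem-psi}, applied to a projective resolution of the Zariski closure of its image, gives $\nu^*\tilde\psi_t=0$. If $D_i$ contains the image of $\nu$, then the form $N_is_1\,dw_i/w_i$ is a holomorphic multiple of $dw_i$, so it pulls back to zero. Therefore $\nu^*s_1$ is flat for a logarithmic connection with nilpotent residue. It vanishes at $0$, so it is zero. The same argument applies to $s_2$.
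\end{proof}

\begin{pro-def}\label{pro-fam}
The admissible primitives define a deformation $\cP\to\Delta$ of $P$ over a ball $\Delta\subset V$, called the \emph{tautological family}. Let $\pi:P\to Y$ be a fibration onto a normal variety whose fibers have Moishezon components. Then $\pi$ extends to a deformation $\cP\to\cY\to\Delta$ which is locally trivial over $Y$.
\end{pro-def}

\begin{proof}
Cover $P$ by finitely many open subsets carrying admissible primitives $s_j$ given by Lemma~\ref{lem-primitive}. The complex conjugates
\begin{equation}\label{eq-coc}
g_{jl}(t)=\overline{s_j\cdot s_l^{-1}}
\end{equation}
form a $1$-cocycle of $\fn_\hol$, which is polynomial in $t$ and trivial for $t=0$. After shrinking the open subsets slightly, the time-one flows of the $g_{jl}(t)$ are defined for $t$ in a small ball $\Delta$. They glue the products of these subsets with $\Delta$ into a proper family $\cP\to\Delta$. Another choice of primitives changes~\eqref{eq-coc} by a coboundary, so it gives the same germ of family.

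Given $\pi$, we can use open subsets $\pi^{-1}(U_j)$ and the primitives $s_j=s_{\pi^{-1}(y_j)}$, for suitable points $y_j\in U_j$. As $\pi_*\cO_P=\cO_Y$, the vector fields $g_{jl}(t)$ descend to $U_j\cap U_l$. Their flows define $\cY$.
\end{proof}

\section{Moishezon members are dense in the tautological family}\label{sec-dense}

We keep the notation of Section~\ref{sec-taut}. Proposition-Definition~\ref{pro-fam}, applied to $P\to T$, gives a deformation $\cT\to\Delta$ of $T$ over $B$. The image of $s_j$ in $\bar\cH$ descends to a primitive $a_j$ of $\psi_t$ on $U_j\subset T$. The transition maps of $\cT_t$ are the translations by the flat sections $\overline{a_j-a_l}$.

We will produce meromorphic functions on $\cT_t$ from the following form of the classical correspondence between Hodge classes and normal functions (compare~\cite{EZ}).

\begin{lem}\label{lem-nf}
Let $m\in F^0M_\bC$, and let $\mathbf T$ be the $\bH_\bC$-torsor on $T^\st$ of local primitives of a closed form representing $m$. There is an $\bH_\bC$-equivariant map of sheaves $z:\mathbf T\to\cE$ with the following property. A general point of each component of $T\setminus T^\st$ has a neighborhood $U$ such that $\mathbf T$ has a section over $U\cap T^\st$ whose image extends to a holomorphic section of $\bar\cE$ over $U$.
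\end{lem}

\begin{proof}
Lift $m$ to a class in $F^1H^2(W,\bC)$. It vanishes in $H^2(W,\cO)$, so it is the coboundary of a torsor $\mathcal Q$ under $\cO_W/\bC$. For a small ball $U\subset T^\st$, the isomorphism classes of liftings of $\mathcal Q$ to an $\cO$-torsor on $W_U$ form a torsor under $H^1(W_U,\bC)=\bH_\bC(U)$. The resulting torsor on $T^\st$ has class $m$, up to a sign which we absorb in $\mathcal Q$. We identify it with $\mathbf T$, and let $z$ send a lifting to its class in $H^1(W_U,\cO)=\cE(U)$.

Now let $U$ be a small ball around a general boundary point. The class $m$ vanishes on the smooth fibers of $W\to T$. By the Clemens--Schmid sequence~\cite{Cle}, its restriction to $W_U$ is a linear combination of classes of divisors lying over the boundary. The $\cO/\bC$-torsors of these divisors are trivial over $T^\st$. After subtracting them, $\mathcal Q$ has a lifting on the whole of $W_U$, whose class lies in $H^1(W_U,\cO)=\bar\cE(U)$.
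\end{proof}

\begin{pro}\label{pro-dense}
Up to shrinking $\Delta$, the manifold $\cP_t$ is projective for a dense set of $t\in\Delta$.
\end{pro}

\begin{proof}
We may assume that all the $\cP_t$ and $\cT_t$ are K\"ahler. The general fibers of $\cP_t\to\cT_t$ are those of $P\to T$, so they are rational. By Theorem~\ref{thm-CF} iii) this map is Moishezon. It is therefore enough to show that $\cT_t$ is Moishezon for a dense set of $t$.

\emph{Step 1: a criterion.}
Let $m=\varepsilon\phi+\beta\in F^0M_\bC$, written as in~\eqref{eq-LH}. Suppose that $m+\varepsilon t$ lies in the rational space $M$ and restricts to an isomorphism $\bH_\bQ\to\bH_\bQ^\gr$. We claim that $\cT_t$ is Moishezon.

Let $(\mathbf T,z)$ be as in Lemma~\ref{lem-nf}. On each torus $T_b$, the multivalued holomorphic function $z$ has periods $\varepsilon\lambda \bmod \cF$, so it is affine. As $\varepsilon$ preserves $\cF$, the translation by a flat section $\lambda$ of $\bH_\bC$ adds $\varepsilon\lambda$ to $z$. Hence we can glue the restrictions of $(\mathbf T,z)$ to the charts of $\cT_t$, using the shifts $\varepsilon(\overline{a_j-a_l})$. We obtain a pair $(\mathbf T_t,z_t)$ on the preimage $\cT_t^\st$ of $B^\st$, with the same behavior at the boundary.

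We compute the class of $\mathbf T_t$. Over a compact deformation retract of $B^\st$, the maps $x\mapsto x+\overline{a_j(x)}$ glue for small $t$ to a diffeomorphism from $T$ to $\cT_t$. It pulls $z_t$ back to $z+\varepsilon\overline{a_j}$, and $\mathbf T_t$ back to the torsor of the sums of $\varepsilon\overline{a_j}$ with local sections of $\mathbf T$. The $\overline{a_j}$ are primitives of $\overline{\psi_t}$, whose class is $t$. So the class of $\mathbf T_t$ is $m+\varepsilon t$.

This class is rational, and it vanishes near the general points of the boundary. So for some integer $n>0$, the torsor $n\mathbf T_t$ is induced by a torsor under the lattice $\bH^\gr$ which is trivial near those points. Then $\exp(nz_t)$ is a well-defined holomorphic map $\cT_t^\st\to A$ over $B$. By Lemma~\ref{lem-nf} it extends holomorphically across a general point of each boundary divisor, so it is meromorphic on $\cT_t$ by Levi's extension theorem. On the fibers it induces an isomorphism in rational homology. Hence it is generically finite, and $\cT_t$ is Moishezon.

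\emph{Step 2: density.}
Let $\fu^-=\bigoplus_{j<0}\fu^{j,-j}$. Every $u'\in\bU(\bR)$ close to $1$ can be written uniquely as $u'=\exp(\xi^-)\exp(\xi^+)$, with small $\xi^-\in\fu^-$ and $\xi^+\in F^0\fu_\bC$. Set
$$t(u')=\xi^-\phi,\qquad m=\exp(\xi^+)\phi=\varepsilon\phi+\beta\in F^0M_\bC .$$
Since $M$ has only three Hodge types, $t(u')\in V$ and $\exp(\xi^-)\phi=\phi+t(u')$. By the discussion following~\eqref{eq-LH},
$$u'\phi=\exp(\xi^-)m=m+\varepsilon\,t(u').$$
If $u'\in\bU(\bQ)u^{-1}$, this class lies in $\bU(\bQ)\phi_0\subset M$. It is close to $\phi$, so it restricts to an isomorphism. By Step 1, $\cT_{t(u')}$ is Moishezon.

The set $\bU(\bQ)u^{-1}$ is dense in $\bU(\bR)$ because $\bU$ is unipotent. The map $u'\mapsto t(u')\in V$ is a submersion at $1$, because $\fu_\bC=\fu_\bR+F^0\fu_\bC$. So the parameters obtained in this way are dense near $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
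The variety $X$ is compound Moishezon, and we may assume that $G$ acts faithfully on it. Apply Proposition~\ref{pro-str}. Choose $\phi$ and $V$ for the $K$-equivariant fibration $T\to B$ as in \S\ref{ssec-par}, and pull everything back to $B'$. Let $P$ be a model of $P^\st\times_BB'$ as in Section~\ref{sec-taut} which maps holomorphically to $\tilde X$. The lifts of the elements of $K$ are bimeromorphic automorphisms of $P$ which preserve $\fn$ and every $\tilde\psi_t$. Let
$$\pi:P\to\tilde X\to X\to Y$$
be the composition. By Theorem~\ref{thm-CF} iii), the fibers of $f$ have Moishezon components. So do those of $\pi$, since $P\to X$ is Moishezon.

For $y\in Y$, let $s_y$ be the primitive along $\pi^{-1}(y)$ given by Lemma~\ref{lem-primitive}. Let $k\in K$, acting on $Y$ through $G$. On a model which resolves the lift of $k$, the pullbacks of $s_y$ and of $s_{ky}$ are two primitives which vanish on the fiber over $y$. By uniqueness they are equal.

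Choose a finite $G$-stable set of points $y$, with $G$-equivariant neighborhoods $U_y$ covering $Y$ over which the $s_y$ are defined. The vector fields $g_{yy'}(t)$ of~\eqref{eq-coc} descend to $\tilde X$, because $P\to\tilde X$ is a fibration onto a normal variety. By the previous paragraph, $k$ sends $g_{yy'}(t)$ to $g_{ky,ky'}(t)$. In particular these fields are invariant under the Galois group of $\tilde X\to X$. So they descend to $f^{-1}(U_y\cap U_{y'})\subset X$, and then to $U_y\cap U_{y'}$. Their flows define deformations
$$\cP\to\cX\to\cY\to\Delta,$$
where $\cP$ is the tautological family, and $\cX\to\cY$ is $G$-equivariantly locally trivial over $Y$. The map $\cP_t\to\cX_t$ is surjective, so $\cX_t$ is Moishezon for a dense set of $t$ by Proposition~\ref{pro-dense}.

Finally, assume that $Y$ is Moishezon. A meromorphic function on $P^\st\times_BB'$ is a family of rational functions on the fibers of $B'\to B$, parameterized by $P^\st$. Since $\cM(P^\st)=\cM(B)$, it comes from $B'$. So the map $P\to Y$ factors meromorphically through $B'$. Our vector fields are vertical over $B'$, hence they descend to zero on $Y$, and $\cY=Y\times\Delta$.
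\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
For i), apply Theorem~\ref{thm-main} to the identity of $X$. Small deformations of $X$ are K\"ahler manifolds, so the Moishezon ones are projective.

For ii), choose a meromorphic fibration $X\dto Y$ with $Y$ compound Moishezon of maximal dimension. By i), $\dim Y<\dim X$. The relative algebraic reduction $Y'$ of Theorem~\ref{thm-CF} i) is again compound Moishezon, so $\dim Y'=\dim Y$. This means that a very general fiber of $X\dto Y$ has algebraic dimension zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bor} A. Borel. Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem. \emph{J. Differential Geom.}, 6:543--560, 1972.

\bibitem{Cam81} F. Campana. R\'eduction alg\'ebrique d'un morphisme faiblement k\"ahl\'erien propre et applications. \emph{Math. Ann.}, 256:157--189, 1981.

\bibitem{Cam85} F. Campana. R\'eduction d'Alban\`ese d'un morphisme propre et faiblement k\"ahl\'erien. I, II. \emph{Compositio Math.}, 54:373--398 and 399--416, 1985.

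\bibitem{Che} Q. Chen. Limits of Hodge structures via holonomic D-modules. arXiv:2103.03983.

\bibitem{Cla} B. Claudon. Smooth families of tori and linear K\"ahler groups. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 27:477--496, 2018.

\bibitem{CHL} B. Claudon, A. H\"oring, and H.-Y. Lin. The fundamental group of compact K\"ahler threefolds. \emph{Geom. Topol.}, 23:3233--3271, 2019.

\bibitem{Cle} C. H. Clemens. Degeneration of K\"ahler manifolds. \emph{Duke Math. J.}, 44:215--290, 1977.

\bibitem{Del} P. Deligne. Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem{Dum} S. Dumitrescu. Structures g\'eom\'etriques holomorphes sur les vari\'et\'es complexes compactes. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 34:557--571, 2001.

\bibitem{EZ} F. El Zein and S. Zucker. Extendability of normal functions associated to algebraic cycles. In \emph{Topics in transcendental algebraic geometry}, Ann. of Math. Stud. 106, pages 269--288. Princeton Univ. Press, 1984.

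\bibitem{FC} G. Faltings and C.-L. Chai. \emph{Degeneration of abelian varieties}. Springer, 1990.

\bibitem{FujD} A. Fujiki. Duality of mixed Hodge structures of algebraic varieties. \emph{Publ. Res. Inst. Math. Sci.}, 16:635--667, 1980.

\bibitem{FujS} A. Fujiki. On the structure of compact complex manifolds in $\cC$. In \emph{Algebraic varieties and analytic varieties}, Adv. Stud. Pure Math. 1, pages 231--302. North-Holland, 1983.

\bibitem{FujA} A. Fujiki. Relative algebraic reduction and relative Albanese map for a fiber space in $\cC$. \emph{Publ. Res. Inst. Math. Sci.}, 19:207--236, 1983.

\bibitem{HW} C. Hacon and P. Wang. Algebraic approximation of minimal models of K\"ahler varieties. arXiv:2612.29544.

\bibitem{Kod} K. Kodaira. On compact analytic surfaces. II, III. \emph{Ann. of Math. (2)}, 77:563--626 and 78:1--40, 1963.

\bibitem{Lin1} H.-Y. Lin. Algebraic approximations of fibrations in abelian varieties over a curve. arXiv preprint, December 2016.

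\bibitem{Lin3} H.-Y. Lin. Algebraic approximations of compact K\"ahler threefolds. arXiv:1710.01083.

\bibitem{Lin2} H.-Y. Lin. Algebraic approximations of compact K\"ahler manifolds of algebraic codimension 1. \emph{Duke Math. J.}, 169:2767--2826, 2020.

\bibitem{Mos} G. D. Mostow. Fully reducible subgroups of algebraic groups. \emph{Amer. J. Math.}, 78:200--221, 1956.

\bibitem{Muk} S. Mukai. Semi-homogeneous vector bundles on an abelian variety. \emph{J. Math. Kyoto Univ.}, 18:239--272, 1978.

\bibitem{PS} C. Peters and J. Steenbrink. \emph{Mixed Hodge structures}. Springer, 2008.

\bibitem{Ros} M. Rosenlicht. Some basic theorems on algebraic groups. \emph{Amer. J. Math.}, 78:401--443, 1956.

\bibitem{Ste} J. Steenbrink. Limits of Hodge structures. \emph{Invent. Math.}, 31:229--257, 1976.

\bibitem{Ver} M. Verbitsky. Tri-analytic subvarieties of hyperk\"ahler manifolds. \emph{Geom. Funct. Anal.}, 5:92--104, 1995.

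\bibitem{Voi} C. Voisin. On the homotopy types of compact K\"ahler and complex projective manifolds. \emph{Invent. Math.}, 157:329--343, 2004.

\end{thebibliography}

\end{document}
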